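\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Zd}{{\mathbb Z^d}}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\s}{\varphi}
\newcommand{\sg}{\sigma}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\uW}{\underline W}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\dist}{dist}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{pro}[teo]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[An interface in a random medium above a hard wall]
{Interface repulsion from quenched bulk randomness:\\ the Lipowsky--Fisher laws}
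\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the harmonic crystal on $\Zd$, $d\ge2$, immersed in a quenched random medium and kept above a hard wall. Lipowsky and Fisher predicted that, if the free interface has roughness exponent $\zeta$, confinement to a slab of width $h$ costs $h^{-2(1-\zeta)/\zeta}$ per site, and a pressure $\lambda$ holds the interface at distance $\lambda^{-\zeta/(2-\zeta)}$ from the wall. We prove both laws at the level of exponents, together with their extensions to long--range wall potentials and to self--affine random walls. The temperature is any positive number. The medium is IID along the interface, with symmetric stationary increments in the height variable and stretched exponential tails. We do not assume that $\zeta$ exists: the results are stated for the upper and lower exponents. The main step shows that the maximum of the free interface exceeds the size of its block averages by at most a subpolynomial factor, outside an event of stretched exponentially small probability. For finite--range media in $d=2,3$ this also gives the scaling relation $\chi=2\zeta+d-2$, up to the boundary contribution $(d-1)/2$, with no unproved hypothesis on the fluctuations.
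\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The harmonic crystal in a random medium}
Let $d\ge2$. An interface is a field $\s\in\R^{\Zd}$, and a medium is a family $V=\{V_x\}_{x\in\Zd}$ of continuous functions on $\R$ with $V_x(0)=0$. For a finite set $\La\subset\Zd$ and a boundary condition $b$, the interface equals $b$ outside $\La$, and in $\La$ it has the law
\begin{equation}\label{eq:Gibbs}
P_\La^b(\dd\s)=\frac1{Z_\La^b(V)}
\exp\Big(-\frac1{4d}\sum_{\{x,y\}}(\s_x-\s_y)^2-\sum_{x\in\La}V_x(\s_x)\Big)\prod_{x\in\La}\dd\s_x .
\end{equation}
The first sum runs over the nearest neighbor bonds that meet $\La$. The medium is random, with law $\bP$, and we always assume:

\begin{itemize}
\item[H.1] {\it Independence}: the functions $V_x$ are IID.
\item[H.2] {\it No preferred height or direction}: $V_0(t+\cdot)-V_0(t)$, for every $t\in\R$, and $V_0(-\,\cdot)$ have the law of $V_0$.
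\item[H.3] {\it Stretched exponential tails}: for some $\gamma\in(0,1]$ and $C<\infty$ the variables $\xi_x=\sup_t|V_x(t)|/(1+|t|)^\gamma$ satisfy $\|\xi_x\|_p\le p^C$ for all $p\ge2$.
\end{itemize}

An inverse temperature in \eqref{eq:Gibbs} can be absorbed by rescaling $\s$ and $V$. This preserves all our hypotheses, so we omit it. Two families of examples should be kept in mind.

\begin{itemize}
\item {\sl Random--field media}: $V_x$ is a two--sided Brownian motion, or more generally a fractional Brownian motion.
\item {\sl Random--bond media}: $V_x=\eta_x-\eta_x(0)$ with $\eta_x$ stationary. By {\sl smoothed white noise} we mean the convolution of a white noise with a compactly supported Lipschitz function of nonzero integral. Point impurities are modelled by convolving a Poisson process with an even function of this type.
\end{itemize}

Set $\La_L=\{1,\dots,L\}^d$, and let $\Prob_L$ be the joint law of $V$ and of $\s\sim P^0_{\La_L}$. The width of the free interface and its roughness exponents are
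\begin{equation}\label{eq:W}
W(L)=1\vee\max_{R\le L}\frac1{R^d}\sum_{x\in\La_R}\E_R|\s_x|,\qquad
\zeta^+=\limsup_{L\to\infty}\frac{\log W(L)}{\log L},\qquad
\zeta^-=\liminf_{L\to\infty}\frac{\log W(L)}{\log L}.
\end{equation}
We write $\zeta$ when the two exponents agree. We will see that $\zeta^+\le1$.

\subsection{Repulsion from a wall: earlier results and predictions}\label{sec:pred}
For $V=0$ and a flat wall the repulsion is logarithmic. Conditioning on positivity in a region of size $N$ lifts the field to height of order $\log N$ in $d=2$ and $\sqrt{\log N}$ in $d\ge3$ \cite{BEF,BDZ,BDG}. The effect of a small pressure towards the wall is analyzed in \cite{Vel}. Bertacchi and Giacomin \cite{BG} showed that quenched randomness of the wall can enhance the repulsion: in $d\ge3$ an IID wall with Gaussian tails changes the constant in front of $\sqrt{\log N}$.

Disorder in the bulk should have a much stronger effect. Suppose that the interface is kept at distance $h$ from the wall. It then meets the wall about once in every region of side $L$, where $L^\zeta=h$, and it pays an elastic energy $(h/L)^2$ per site. This led Lipowsky and Fisher \cite{LF} (see also the review \cite{FLN}) to two predictions.

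\begin{itemize}
\item {\sl Steric repulsion}: confinement at scale $h$ costs $h^{-\tau(\zeta)}$ per site, where
\[
\tau(z)=2(1-z)/z .
\]
\item {\sl Complete wetting}: under a pressure $\lambda\searrow0$ the distance from the wall diverges like $\lambda^{-\zeta/(2-\zeta)}$. A repulsive wall potential decaying like $h^{-q}$ matters only if $q<\tau(\zeta)$, and the distance is then $\lambda^{-1/(1+q)}$.
\end{itemize}

Kardar and Indekeu \cite{KI} argued that on a self--affine wall of exponent $\alpha$ one should replace $\zeta$ by $\zeta\vee\alpha$.

The closest mathematical work concerns the model without a wall, at zero temperature. For smoothed white noise and $d\le3$, Dembin, Elboim, Hadas and Peled \cite{DEHP} place the roughness exponent between $(4-d)/5$ and $(4-d)/4$. They also prove versions of both inequalities in the relation $\chi=2\zeta+d-2$ of \cite{HH}, where $\chi$ is the exponent of the energy fluctuations. One inequality involves the average height and the other the maximal height, and their formulation in terms of exponents assumes tail bounds at the conjectured scales. For fractional Brownian media, Dembin, Elboim and Peled \cite{DEP} determine the exponents and the tails. We know of no earlier proof of the Lipowsky--Fisher laws for an interface of dimension $d\ge2$ in a random medium.

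\subsection{The model with a wall}
The wall is a field $\sg\in\R^\Zd$, independent of $V$. From now on $\bP$ and $\bE$ refer to the pair $(V,\sg)$. We assume:

\begin{itemize}
\item[H.4] {\it Flat, IID or self--affine wall}: either $\sg$ is IID with $\|\sg_0\|_p\le p^C$ for $p\ge2$, in which case we set $\alpha=0$, or $\sg$ is centered Gaussian with $\bE(\sg_x-\sg_y)^2=c|x-y|^{2\alpha}$ for some $c>0$ and $\alpha\in(0,1)$.
\end{itemize}

We write $\psi=\s-\sg$ for the distance from the wall. The wall acts through the potential $U(s)=\lambda s+u(s)$, $s\ge0$, with $\lambda>0$. Either $u=0$, in which case we set $q=\infty$, or $u$ is $C^1$ and for some $q>0$
\[
c(1+s)^{-1-q}\le-u'(s)\le C(1+s)^{-1-q}.
\]
Let $P_\La^+$ be the probability measure proportional to $\prod_{x\in\La}\one_{\{\psi_x\ge0\}}e^{-U(\psi_x)}P_\La^\sg(\dd\s)$, and let $\Prob_\La^+$ be the corresponding joint law of disorder and interface. The thickness of the wetting layer is the increasing limit
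\[
\ell(\lambda)=\lim_{\La\nearrow\Zd}\E_\La^+[\psi_x].
\]
By H.2 and the stationarity of the increments of $\sg$ it does not depend on $x$. The quenched cost of confinement between two parallel copies of the wall is
\[
F_N(h)=-\frac1{N^d}\,\bE\log P^\sg_{\La_N}\big(|\psi_x|\le h\text{ for every }x\in\La_N\big).
\]

\subsection{Main results: steric repulsion and complete wetting}

\begin{teo}\label{th:steric}
Assume H.1--H.4, set $z^\pm=\zeta^\pm\vee\alpha$, and suppose that $0<z^-\le z^+<1$. For every $\eps>0$ and all sufficiently large $h$,
\[
h^{-\tau(z^-)-\eps}\le\liminf_{N\to\infty}F_N(h)\le\limsup_{N\to\infty}F_N(h)\le h^{-\tau(z^+)+\eps}.
\]
\end{teo}

The second result shows that the thickness is set by the strongest of three mechanisms: the medium, the roughness of the wall and the wall potential.

\begin{teo}\label{th:wet}
Assume H.1--H.4 and set $z^\pm=\max\{\zeta^\pm,\alpha,2/(2+q)\}$. Then $\ell(\lambda)$ is finite and
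\[
\limsup_{\lambda\searrow0}\frac{\log\ell(\lambda)}{\log(1/\lambda)}=\frac{z^+}{2-z^+},
\qquad
\liminf_{\lambda\searrow0}\frac{\log\ell(\lambda)}{\log(1/\lambda)}=\frac{z^-}{2-z^-}.
\]
\end{teo}

The value $z=2/(2+q)$ gives the exponent $1/(1+q)$, as predicted. For a flat wall and $u=0$, the wetting exponent exists if and only if $\zeta$ does.

\subsection{The free interface: a single roughness exponent}
Both theorems rest on a statement with no wall in it. Set $\s^*=\max_x|\s_x|$, and measure the width by signed block averages:
\[
\uW(L)=1\vee\max_{R\le L}\ \max_{D}\ \frac1{R^d}\,\E_R\Big|\sum_{x\in D}\s_x\Big|,
\]
where $D$ runs over the cubes contained in $\La_R$. Clearly $\uW\le W$.

\begin{teo}\label{th:max}
Assume H.1--H.3. For every $\eps>0$ there is $\kappa>0$ such that, for all sufficiently large $N$, all $L\le N$ and $p=N^\kappa$,
\[
\E_L\big[(\s^*)^p\big]^{1/p}\le N^\eps\,\uW(N)
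\qquad\text{and}\qquad
\Prob_L\big(\s^*>N^\eps\,\uW(N)\big)\le e^{-N^\kappa}.
\]
In particular $W(N)=N^{o(1)}\uW(N)$.
\end{teo}

Thus block averages, heights and the maximum, in any fixed moment, all define the same exponents $\zeta^\pm$. This allows us to prove the scaling relation for the following media, which include both random--bond examples above.

\begin{itemize}
\item[H.5] {\it Finite range}: $V_x=\eta_x-\eta_x(0)$, where the $\eta_x$ are IID stationary processes with $\eta_x(0)\in L^4$. The restrictions of $\eta_x$ to $(-\infty,0]$ and $[t_0,\infty)$ are independent for some $t_0$, and H.3 holds for every $\gamma>0$.
\end{itemize}

Let $X_L=\log Z^0_{\La_L}(V)-\sum_{x\in\La_L}\eta_x(0)$ be the logarithm of the partition function in the medium $\eta$, and set $\chi^+=\limsup_L\log\var(X_L)/(2\log L)$.

\begin{teo}\label{th:scaling}
Assume H.1--H.3 and H.5, and let $d\in\{2,3\}$. Then
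\[
\chi^+\vee\frac{d-1}2=\big(2\zeta^++d-2\big)\vee\frac{d-1}2 .
\]
\end{teo}

The value $(d-1)/2$ accounts for the sites next to the boundary.

\subsection{Random--field and random--bond media}
To apply the theorems we need the positive temperature counterparts of the exponent bounds of \cite{DEHP,DEP}.

\begin{teo}\label{th:values}
Let $d\in\{2,3\}$.
\begin{enumerate}
\item For fractional Brownian media of Hurst index $H\in(0,1)$, $\zeta=(4-d)/(4-2H)$.
\item For smoothed white noise, $(4-d)/5\le\zeta^-\le\zeta^+\le(4-d)/4$. Hence $\chi^+=2\zeta^++d-2$.
\end{enumerate}
\end{teo}

Consider the physical dimension $d=2$ and a flat or IID wall. In a Brownian medium the cost of confinement is $h^{-1+o(1)}$ and $\ell(\lambda)=\lambda^{-1/2+o(1)}$. This thickness is unchanged by a van der Waals potential, $q=2$. In smoothed white noise the same potential dominates, and $\ell(\lambda)=\lambda^{-1/3+o(1)}$.

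\subsection{On the results, on the method and on what remains open}
The heuristic argument of Subsection~\ref{sec:pred} assumes that the interface has a single width. But $\zeta$ is defined through the typical height, whereas a hard wall acts on the extreme one. If rare regions carried polynomially larger excursions, these would determine the repulsion. For fractional Brownian media Gaussian concentration gives tails at the correct scale, as in \cite{DEP}. For random--bond media the correct scale is unknown, and standard concentration inequalities work at a scale which is expected to be too large. The same obstacle is behind the hypotheses in Chatterjee's proof of the scaling relation for first passage percolation \cite{Cha}. For rotationally invariant planar models it was removed by Basu, Sidoravicius and Sly \cite{BSS}.

Our proof of Theorem~\ref{th:max} uses monotonicity in place of concentration. It has three steps.
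\begin{enumerate}
\item A sample of the interface is represented, in all cubes at once, as a monotone random function of its boundary values. For fixed boundary values this function is the harmonic extension plus a copy of the free interface.
\item If the theorem fails, there is a scale at which a high moment of $\s^*$ is polynomially larger than the block averages, and has grown at a polynomial rate from all smaller scales. At that scale the interface is H\"older continuous. Hence in most somewhat smaller cubes the maximum is small as well.
\item We press the interface down with superharmonic barriers, modifying the barrier in each cube where the comparison fails. A modification may create new failures, but their number is controlled by a subcritical exploration. The resulting bound contradicts the choice of scale.
\end{enumerate}
The second step is in the spirit of large--scale regularity in homogenization \cite{AL}, and the third is related to the supersolutions used for pinning in \cite{DDS}. The shift identity \eqref{eq:shift} below is the classical statistical tilt symmetry, and it is the basic tool of \cite{DEHP,DEP}. Corollary~\ref{cor:apriori} and Section~\ref{sec:regimes} adapt arguments from those two papers, with Theorem~\ref{th:max} and Lemma~\ref{lem:osc} as the new inputs.

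We leave several questions open. All our estimates allow subpolynomial corrections. We do not prove that $\zeta^-=\zeta^+$ for random--bond media. We do not treat attractive wall potentials, that is, the critical wetting part of \cite{LF}. Finally, the proofs use that the interaction is quadratic and that the height is scalar.

\subsection{Plan of the paper, notation and preliminary facts}
Theorem~\ref{th:max} is proved in Section~\ref{sec:free}, Theorem~\ref{th:wet} in Section~\ref{sec:wet} and Theorem~\ref{th:steric} in Section~\ref{sec:steric}. Section~\ref{sec:regimes} contains the proofs of Theorems~\ref{th:scaling} and~\ref{th:values}.

Distances on $\Zd$ are in the sup norm $\|\cdot\|$, a cube of side $R$ is a translate of $\La_R$, and $\partial\La$ is the outer vertex boundary. The constants $c,C>0$ may change from line to line. They may depend on the model and on auxiliary exponents such as $\eps$, but not on length scales or on $\lambda$. We set $\Delta f_x=\frac1{2d}\sum_{y\sim x}(f_y-f_x)$. We write $\cH_\La b$ for the harmonic extension of $b$ to $\La$, and $G_\La$ for the Green function of the simple random walk killed outside $\La$. For a cube $Q\subset\La_L$ of side $R$,
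\begin{equation}\label{eq:Green}
G_{\La_L}\one_Q\le CR^2\log(2L/R).
\end{equation}
Indeed the walk is in $Q$ at time $n$ with probability at most $CR^2/n$, and its exit time from $\La_L$ has geometric tails on the scale $L^2$.

\smallskip\noindent{\it Monotonicity.}
The measures \eqref{eq:Gibbs}, with arbitrary additional one--site potentials or constraints, are Markov fields. They satisfy the FKG inequality and increase stochastically with the boundary condition \cite{Pre}. In particular, multiplying the density by an increasing function raises the field stochastically.

\smallskip\noindent{\it Shifts.}
Set $(T_gV)_x=V_x(g_x+\cdot)-V_x(g_x)$. By H.1 and H.2, $T_gV$ has the law of $V$ for deterministic $g$, and $\bE V_x(t)=0$. Tilt $P_\La^b$ by $e^{\langle f,\s\rangle}$, and let $g=\cH_\La b+G_\La f$. Completing the square shows that $\s-g$ has the law $P_\La^0$ in the medium $T_gV$. So, for deterministic $b$ and $f$ and after averaging over $V$,
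\begin{equation}\label{eq:shift}
\s-\cH_\La b-G_\La f\ \text{ is distributed as the free interface in $\La$.}
\end{equation}
For $b=0$ the same computation gives
\begin{equation}\label{eq:shiftZ}
\log E_\La^0\big[e^{\langle f,\s\rangle}\big]=\tfrac12\langle f,g\rangle+S_g,\qquad
S_g=\log Z_\La^0(T_gV)-\log Z_\La^0(V)-\sum_{x\in\La}V_x(g_x).
\end{equation}
By H.2, $\s$ and $-\s$ have the same law under $\Prob_L$.

\smallskip\noindent{\it A crude bound.}
There is an integer $C_0$ such that under $\Prob_L$
\begin{equation}\label{eq:crude}
\|\s^*\|_p\le(pL)^{C_0}\qquad\text{for all }p\ge2,\ L\ge1.
\end{equation}
To see this, set $\Xi=1+\sum_{x\in\La_L}\xi_x$. The elastic energy is at least $(\s^*)^2/(4dL)$, and the potential energy is at most $\Xi(1+\s^*)$ in absolute value. Integrating over $[0,1]^{\La_L}$ gives $Z^0_{\La_L}\ge e^{-CL^d-2\Xi}$. Hence $E^0_{\La_L}\exp((\s^*)^2/(16dL))\le\exp(CL^{d+1}+CL\Xi^2)$, and \eqref{eq:crude} follows from H.3.

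\section{The free interface: from block averages to the maximum}\label{sec:free}

In this section $\La=\La_L$, we work under $\Prob_L$, and $\s=0$ outside $\La$. For an integer $r\ge0$ set
\[
\omega(r)=\max\{|\s_x-\s_y|:\ x,y\in\Zd,\ \|x-y\|\le r\}.
\]
The {\sl core} of a cube $Q\subset\La$ of side $R$ is the set of $x\in Q$ with $\dist(x,\La\setminus Q)\ge R/4$. For each $R\le L$, every site of $\La$ lies in the core of some cube of side $R$.

\subsection{Three lemmas}
The first lemma lets us compare a thermal sample with barriers as if it were a ground state.

\begin{lem}\label{lem:maps}
For every cube $Q\subset\La$ there is a random map $\Phi_Q:\R^{\partial Q}\to\R^Q$, defined on the same space as $(V,\s)$, such that:
\begin{enumerate}
\item[(a)] $\s=\Phi_Q(\s)$ on $Q$;
\item[(b)] $b\le b'$ implies $\Phi_Q(b)\le\Phi_Q(b')$;
\item[(c)] for deterministic $b$, $\Phi_Q(b)-\cH_Qb$ is distributed as the free interface in $Q$;
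\item[(d)] the maps attached to cubes at mutual distance at least $2$ are independent.
\end{enumerate}
\end{lem}

\begin{proof}
We use the Rosenblatt transform \cite{Ros}. List the sites of $Q$ as $x_1,\dots,x_n$. Let $F_i(\cdot\,|\,\s)$ be the distribution function of $\s_{x_i}$ given $V$ and the values of $\s$ outside $\{x_i,\dots,x_n\}$. It is continuous and strictly increasing. It depends only on the medium in $Q$ and on the heights in $\partial Q\cup\{x_1,\dots,x_{i-1}\}$, and it is nonincreasing in these heights.

Set $\upsilon_i^Q=F_i(\s_{x_i}|\s)$. Given $V$ and the field outside $Q$, the vector $\upsilon^Q$ is uniform on $(0,1)^n$. Define $\Phi_Q(b)$ by imposing $b$ on $\partial Q$ and solving $F_i=\upsilon^Q_i$ for $i=1,\dots,n$ in turn. Then (a) and (b) hold. Given $V$, the field $\Phi_Q(b)$ has law $P_Q^b$, so (c) is \eqref{eq:shift}. If $\dist(Q,Q')\ge2$, then $\upsilon^{Q'}$ is a function of $V$ and of the field outside $Q$. So the vectors attached to the cubes in (d) are independent of each other and of $V$. Since $\Phi_Q$ is a function of $\upsilon^Q$ and $\{V_x\}_{x\in Q}$, (d) follows from H.1.
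\end{proof}

The second lemma turns bounds on the maximum in smaller cubes into a H\"older estimate.

\begin{lem}\label{lem:osc}
Fix $\theta,\kappa\in(0,1)$, let $N$ be sufficiently large, and set $p=N^\kappa$. Suppose that $L\le N$, $\Gamma\ge1$ and $\E_r[(\s^*)^p]^{1/p}\le\Gamma r^\theta$ for all $r\le L$. Then under $\Prob_L$
\[
\|\omega(r)\|_p\le p\,\Gamma r^\theta\qquad\text{for all }r\ge1 .
\]
\end{lem}

\begin{proof}
Set $K=\lfloor p^{1/(3d)}\rfloor$ and $A=\sup_{r\ge1}\|\omega(r)\|_p/(\Gamma r^\theta)$, which is finite. If $Kr\ge L$, then $\omega(r)\le2\s^*$ gives $\|\omega(r)\|_p\le2K\Gamma r^\theta$. So let $R=Kr<L$. Put $T=N^{4C_0+1}$. By \eqref{eq:crude},
\begin{equation}\label{eq:trunc}
\big\|2\s^*\one_{\{\s^*>T\}}\big\|_p\le2\|\s^*\|_{2p}^2/T\le1 .
\end{equation}

Tile $\Zd$ by cubes of side $r'+1$, where $r'=\lfloor r/K\rfloor$. Consider the pairs $(Q,b)$ in which $Q\subset\La$ is a cube of side $R$ and $b:\partial Q\to\mathbb Z\cap[-T,T]$ vanishes outside $\La$ and is constant on the trace of each tile on $\partial Q\cap\La$. There are at most $N^d(3T)^{CK^{2d}}\le e^p$ such pairs. By Lemma~\ref{lem:maps}(c),
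\[
Y=\max_{(Q,b)}\max_Q|\Phi_Q(b)-\cH_Qb|\qquad\text{satisfies}\qquad\|Y\|_p\le e\,\Gamma R^\theta .
\]
On $\{\s^*\le T\}$, for each $Q$ there are two such boundary conditions with $b^-\le\s\le b^+$ and $b^+-b^-\le\omega(r')+2$ on $\partial Q$. By (a) and (b),
\begin{equation}\label{eq:harm}
|\s-\cH_Q\s|\le Y+\omega(r')+2\qquad\text{on }Q .
\end{equation}

Now take $x\in\La$ and $y$ with $\|x-y\|\le r$, and choose $Q$ with $x$ in its core. If $y\in\La$, then $y\in Q$. If $y\notin\La$, we may replace it by a point of $\partial\La$ closest to $x$ along a coordinate axis, which lies in $\partial Q$. We claim that
\begin{equation}\label{eq:grad}
|\cH_Q\s(x)-\cH_Q\s(y)|\le C\omega(R)/K .
\end{equation}
Recall that a function which is harmonic and bounded by $1$ in a ball of radius $n$ has gradient at most $C/n$ at the center \cite[Theorem~1.7.1]{Law}. If $\partial Q\subset\La$, apply this to $\cH_Q\s-\s_x$ along a path from $x$ to $y$. Otherwise $\cH_Q\s$ vanishes on the faces of $\partial Q$ outside $\La$, and it is bounded by $2\omega(R)$. Odd reflection across these faces extends it harmonically to a box whose complement is at distance at least $R/4$ from $x$, and the same estimate applies. This proves \eqref{eq:grad}.

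By \eqref{eq:trunc}, \eqref{eq:harm} and \eqref{eq:grad},
\[
\|\omega(r)\|_p\le2e\,\Gamma(Kr)^\theta+2\|\omega(r')\|_p+5+CK^{-1}\|\omega(Kr)\|_p .
\]
Hence $A\le11K+(2K^{-\theta}+CK^{\theta-1})A$. For large $N$ this gives $A\le22K\le p$.
\end{proof}

The third lemma is the comparison step. Let $\cQ$ be a family of cubes of side $R$ in $\La$ whose cores cover $\La$. For $D\subset\La$ set $\Psi_D=\one_\La+R^{-2}G_\La\one_D$. Given $0<a\le s$, an integer $J$ and a subfamily $\cD\subset\cQ$, define the barriers
\[
b_{\cD,j}=32a\,\Psi_\La+32s\sum_{Q\in\cD}\Psi_Q+ja\,\one_\La,\qquad j=0,1,\dots,J .
\]
We call $Q\in\cQ$ {\sl $\cD$--bad} if $\max_Q(\Phi_Q(b_{\cD,j})-\cH_Qb_{\cD,j})>a$ for some $j\le J$.

\begin{lem}\label{lem:barrier}
Suppose that $\s\le Ja$, that no cube of $\cQ\setminus\cD$ is $\cD$--bad, and that either $\cD=\emptyset$ or $\omega(R)\le s$. Then
\[
\s\le Ca(L/R)^2+Cs\,|\cD|\log(2L/R).
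\]
\end{lem}

\begin{proof}
The functions $\one_\La$ and $\Psi_D$ are superharmonic in $\La$. Let $x$ be in the core of $Q\subset D$. The difference $\Psi_D(x)-\cH_Q\Psi_D(x)$ equals the probability that the walk from $x$ leaves $Q$ at a point outside $\La$, plus $R^{-2}$ times its mean exit time from $Q$. The mean exit time is the mean squared displacement, and an exit inside $\La$ requires a displacement of at least $R/4$. So this difference is at least $1/16$. Consequently $b=b_{\cD,j}$ satisfies $\cH_Qb\le b-2a$ on the core of every $Q\in\cQ$, and $\cH_Qb\le b-2s$ on the core of every $Q\in\cD$.

Suppose that $\s\le b$. Take $x\in\La$ and $Q\in\cQ$ with $x$ in its core. If $Q\notin\cD$, then
\[
\s_x=\Phi_Q(\s)_x\le\Phi_Q(b)_x\le\cH_Qb(x)+a\le b_x-a .
\]
If $Q\in\cD$, then $\s_x\le\cH_Q\s(x)+\omega(R)\le\cH_Qb(x)+s\le b_x-a$. Thus $\s\le b_{\cD,j}$ implies $\s\le b_{\cD,j-1}$. Starting from $j=J$ we reach $\s\le b_{\cD,0}$, and \eqref{eq:Green} completes the proof.
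\end{proof}

\subsection{Proof of Theorem~\ref{th:max}}
It is enough to prove the moment bound, since the tail bound follows from it, used with $\eps/2$, by Markov's inequality. Let $\eps<1$ and $\theta=\eps/2$. Fix $\delta>0$ so small that $M=N^\delta$ satisfies
\begin{equation}\label{eq:delta}
M^{4/\theta}\le N^{\theta/(2C_0)},\qquad M^{8d/\theta+d+9}\le N^\theta .
\end{equation}
Set $\kappa=\delta\theta/4$, so that $p=N^\kappa=M^{\theta/4}$. Write $B(r)=\E_r[(\s^*)^p]^{1/p}$. We suppose that $N$ is large and that $B(r)>N^\eps\,\uW(N)$ for some $r\le N$, and we derive a contradiction.

\smallskip\noindent{\it Step 1: choice of the scale.}
Let $L$ maximize $B(r)r^{-\theta}$ over $1\le r\le N$. Call the maximum $\Gamma$, and set $B=B(L)=\Gamma L^\theta$. Then
\begin{equation}\label{eq:Blarge}
B\ge\Gamma\ge N^\theta\,\uW(N).
\end{equation}
By \eqref{eq:crude} and \eqref{eq:delta} this forces $L\ge N^{\theta/(2C_0)}\ge M^{4/\theta}$. Lemma~\ref{lem:osc} applies to every $L'\le L$ and gives
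\begin{equation}\label{eq:holder}
\|\omega(r)\|_p\le p\,(r/L)^\theta B\qquad\text{under }\Prob_{L'} .
\end{equation}

\smallskip\noindent{\it Step 2: a typical smaller cube is flat.}
Set $R=\lfloor L/M\rfloor$. We claim that
\begin{equation}\label{eq:typical}
\Prob_R\big(\s^*>M^{-3}B\big)\le M^{-d-5}.
\end{equation}
Let $r=\lfloor LM^{-4/\theta}\rfloor\ge1$, and cover $\La_R$ by at most $(2R/r)^d$ cubes $D\subset\La_R$ of side $r$. Then
\[
\s^*\le\omega(r)+\sum_Dr^{-d}\Big|\sum_{x\in D}\s_x\Big| .
\]
By \eqref{eq:holder}, the first term exceeds $M^{-3}B/2$ with probability at most $(2p/M)^p\le2^{-p}$. By \eqref{eq:Blarge}, the second has mean at most $C(R/r)^{2d}\,\uW(N)\le CM^{8d/\theta}N^{-\theta}B$. By \eqref{eq:delta} it therefore exceeds $M^{-3}B/2$ with probability at most $CM^{-d-6}$. This proves \eqref{eq:typical}.

\smallskip\noindent{\it Step 3: exploration of the bad cubes.}
We return to $\Prob_L$. Choose a family $\cQ$ of at most $CM^d$ cubes of side $R$ whose cores cover $\La$, each of them within distance $1$ of at most $C$ others. It suffices to space their positions by $\lfloor R/4\rfloor$ in each coordinate, including the two extreme positions. Let $s_0=M^{-\theta}B\ge1$, fix $s\ge s_0$, and set
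\[
a=s/M^2\ge M^{-3}B,\qquad J=\lceil M^4\rceil .
\]
For a deterministic $\cD$, Lemma~\ref{lem:maps}(c) and \eqref{eq:typical} show that a given cube is $\cD$--bad with probability at most $2M^{-d-1}$.

Start from $\cD_0=\emptyset$. If some cube outside $\cD_k$ is $\cD_k$--bad, let $Q_{k+1}$ be the first one in a fixed order. Obtain $\cD_{k+1}$ by adding to $\cD_k$ all cubes of $\cQ$ within distance $1$ of $Q_{k+1}$. Let $\nu(s)$ be the number of steps made before the procedure stops.

A possible sequence $Q_1,\dots,Q_k$ consists of cubes at mutual distance at least $2$, and it determines $\cD_0,\dots,\cD_{k-1}$. For a fixed sequence, the event that $Q_i$ is $\cD_{i-1}$--bad depends only on $\Phi_{Q_i}$. These events are independent by Lemma~\ref{lem:maps}(d). Summing over the sequences,
\begin{equation}\label{eq:explore}
\Prob_L(\nu(s)\ge k)\le\big(CM^d\cdot2M^{-d-1}\big)^k\le2^{-k}.
\end{equation}
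If $\omega(R)\le s$, then $\s\le\lceil L/R\rceil s\le Ja$. So Lemma~\ref{lem:barrier}, applied to the final family, gives
\begin{equation}\label{eq:out}
\s\le Cs\,(1+\nu(s))\log M\qquad\text{on }\{\omega(R)\le s\}.
\end{equation}

\smallskip\noindent{\it Step 4: conclusion.}
Let $T$ be as in \eqref{eq:trunc}, and consider the values $s=2^is_0$ with $0\le i\le\lceil\log_2(2T)\rceil$. On $\{\s^*\le T\}$ one of them satisfies $\omega(R)\le s\le s_0+2\omega(R)$. By \eqref{eq:explore}, all of them satisfy $\nu(s)\le p^2$ outside an event $\mathcal B$ of probability at most $C2^{-p^2}\log N$. The Cauchy--Schwarz inequality and \eqref{eq:crude} give $\|\s^*\one_{\mathcal B}\|_p\le1$. Combining this with \eqref{eq:trunc}, \eqref{eq:out}, \eqref{eq:holder} and the symmetry $\s\to-\s$, we get
\[
B\le2\big\|(\max_x\s_x)^+\big\|_p\le4+Cp^2\big(s_0+\|\omega(R)\|_p\big)\log M\le4+Cp^3M^{-\theta}B\log M .
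\]
Since $p^3M^{-\theta}=M^{-\theta/4}$ and $B\ge N^\theta$, this is impossible for large $N$. \qed

\subsection{Two consequences}

\begin{cor}\label{cor:apriori}
$\zeta^+\le(4-d)^+/(4-2\gamma)\le1$.
\end{cor}

\begin{proof}
Let $D\subset\La_R$ and $t>0$, and set $f=tR^{-2}\one_D$ and $g=G_{\La_R}f$. Then $0\le g\le Ct$ and $\langle f,g\rangle\le Ct^2R^{d-2}$. By Jensen's inequality, $E^0_{\La_R}[\langle f,\s\rangle^+]\le\log(1+E^0_{\La_R}[e^{\langle f,\s\rangle}])$. So \eqref{eq:shiftZ} and symmetry give
\begin{equation}\label{eq:avg}
\frac1{R^d}\,\E_R\Big|\sum_{x\in D}\s_x\Big|\le Ct+\frac{CR^{2-d}}t\big(1+\bE|S_g|\big).
\end{equation}
Replacing $V_x$ by an independent copy lowers $\log Z^0_{\La_R}$ by at most $(\xi_x+\xi_x')E^0_{\La_R}[(1+\s^*)^\gamma]$, again by Jensen's inequality. The Efron--Stein inequality \cite[Theorem~3.1]{BLM} then gives $\var(\log Z^0_{\La_R})\le CR^d\|1+\s^*\|_4^{2\gamma}$. The variables $V_x(g_x)$ are independent and centered. By Theorem~\ref{th:max}, for $R\le N$,
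\[
\bE|S_g|\le CR^{d/2}\big(t+N^\eps\,\uW(N)\big)^\gamma .
\]
Take $t=c\,\uW(N)$ in \eqref{eq:avg}, with $c$ small, and maximize over $D$ and $R\le N$. This gives $\uW(N)^{2-\gamma}\le CN^{(2-d/2)^++\eps}$, and $W(N)=N^{o(1)}\uW(N)$.
\end{proof}

\begin{cor}\label{cor:growth}
For every $\eps>0$ there is $c>0$ such that, for all sufficiently large $L$ and all $n\ge L$,
\[
\Prob_n\big(\s^*>L^\eps W(L)(n/L)^2\big)\le e^{-n^c}.
\]
\end{cor}

\begin{proof}
If $n\ge L^5$, the threshold is at least $n^{8/5}$, so Theorem~\ref{th:max} and $\zeta^+\le1$ suffice. If $n<L^5$, use Lemma~\ref{lem:barrier} in $\La_n$ with all cubes of side $L$, with $\cD=\emptyset$, $a=s=L^{\eps/2}W(L)$ and $J=\lceil en^{2C_0}\rceil$. By \eqref{eq:crude} with $p=n$ and Theorem~\ref{th:max}, its hypotheses fail with probability at most $e^{-n}+n^d(J+1)e^{-L^\kappa}$. The same holds for $-\s$.
\end{proof}

\section{Complete wetting}\label{sec:wet}

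We bound the thickness from below and from above at a single scale $L$, and then choose $L$.

\subsection{Lower bounds}

\begin{pro}\label{pro:lower}
For all $\lambda>0$ and $L\ge1$:
\begin{enumerate}
\item $\ell(\lambda)\ge\frac12(W(L)-1)-C\lambda L^2$;
\item if $\alpha>0$, then $\ell(\lambda)\ge cL^\alpha-C\lambda L^2$;
\item if $q<\infty$, then $1+\ell(\lambda)\ge c\lambda^{-1/(1+q)}$.
\end{enumerate}
\end{pro}

\begin{proof}
Let $Q$ be a cube of side $R\le L$. Removing the wall and the potential $u$ from $P_Q^+$ lowers the field. Since $\psi\ge0$ under $P^+_Q$, \eqref{eq:shift} gives, for $x\in Q$,
\[
\ell(\lambda)\ge E\big[(\s'_x+Y_x)^+\big]-C\lambda L^2,\qquad Y_x=\cH_Q\sg(x)-\sg_x ,
\]
where $\s'$ is a free interface in $Q$, independent of $\sg$. Both $\s'_x$ and $Y_x$ are centered, so the expectation is at least $\frac12\max(E|\s_x'|,E|Y_x|)$. Averaging over $x$ and maximizing over $R$ gives (1).

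For (2) take $R=L$ and $x$ a central site. Then $Y_x=\int\sg\,\dd\mu$ for a signed measure $\mu$ of total mass zero, and $\var(Y_x)=c\int_{\R^d}|\hat\mu(k)|^2|k|^{-d-2\alpha}\dd k$. Let $\rho$ be smooth, supported in the ball of radius $1/4$, with $\rho(0)=1$. The Cauchy--Schwarz inequality in Fourier variables gives
\[
1=\Big|\int\rho\big((y-x)/L\big)\,\mu(\dd y)\Big|\le CL^{-\alpha}\var(Y_x)^{1/2}.
\]
Since $Y_x$ is Gaussian, (2) follows.

For (3) we may assume $\ell(\lambda)<\infty$. Let $Z^+(V)$ be the partition function of the model with the wall in $\La$, and let $g=t\one_{\{x\}}$ with $t>0$ and $x\in\La$. The translation $\s\to\s+g$ preserves the constraint, so
\[
Z^+(T_{-g}V)\ge e^{V_x(-t)}Z^+(V)\,E_\La^+\exp\big(t\Delta\s_x-t^2/2-U(\psi_x+t)+U(\psi_x)\big).
\]
Take logarithms, which are integrable by H.3 and H.4, and then expectations. Jensen's inequality and $t\searrow0$ give $\E_\La^+[U'(\psi_x)]\ge\E_\La^+[\Delta\s_x]=\E_\La^+[\Delta\psi_x]$. The right--hand side tends to $0$ as $\La\nearrow\Zd$. By convexity, the left--hand side is at most $\lambda-c(1+\ell(\lambda))^{-1-q}$.
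\end{proof}

\subsection{Upper bounds}

\begin{pro}\label{pro:upper}
For every $\eps\in(0,1/4)$ there is $c>0$ such that the following holds for all sufficiently large $L$. If
\begin{equation}\label{eq:cond}
\lambda L^2\ge L^{2\eps}\max\big\{W(L),\,L^\alpha,\,L^{2/(2+q)}\big\},
\end{equation}
then for every finite $\La$, every $x$ and every $j\ge0$,
\[
\Prob_\La^+\big(\psi_x>4^j\lambda L^2\big)\le\exp\big(-(2^jL)^c\big).
\]
In particular $\E^+_\La[\psi_x^4]\le C(\lambda L^2)^4$ and $\ell(\lambda)\le C\lambda L^2$.
\end{pro}

\begin{proof}
We may take $x=0$ and, by H.2, replace $\sg$ by $\sg-\sg_0$. Write $D_n=\{-n,\dots,n\}^d$. Fix a smooth $\rho:\R^d\to[1/2,4]$ which equals $1/2$ on $[-3/2,3/2]^d$ and $4$ outside $(-2,2)^d$. For $n\ge L$ set
\[
m_n=c_1\lambda n^2,\qquad g_y=m_n\,\rho(y/n),
\]
with $c_1\in(0,1]$ so small that $|\Delta g|\le\lambda/2$. We show that if $\La\supset D_{2n}$, then
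\begin{equation}\label{eq:step}
\Prob_\La^+\Big(\max_{\partial D_{2n}}\s\le m_{2n},\ \max_{D_{n+1}}\s>m_n\Big)\le e^{-n^c}.
\end{equation}

By \eqref{eq:cond}, $m_n\ge c_1n^{\alpha+2\eps}$. So by H.4,
\begin{equation}\label{eq:wall}
\bP\Big(\max_{D_{2n+1}}\sg>m_n/8\Big)\le e^{-n^c}.
\end{equation}
Fix $\sg$ outside this event. Let $\mu$ be the measure without wall in $D_{2n}$, with boundary condition $m_{2n}=4m_n$, tilted by $e^{-\langle\Delta g,\s\rangle}$. At heights $\s_y\ge m_n/4$ we have $\psi_y\ge m_n/8$, and \eqref{eq:cond} gives
\[
U'(\psi_y)\ge\lambda-C(m_n/8)^{-1-q}\ge\lambda/2\ge\Delta g_y .
\]
Now condition $P^+_\La$ on values outside $D_{2n}$ which are at most $m_{2n}$ on $\partial D_{2n}$. Raise the boundary condition to $m_{2n}$, raise the wall to $m_n/4$, and replace $U$ by the linear potential with slopes $\Delta g_y$. Each operation raises the field, and the result is $\mu(\,\cdot\,|\,\s\ge m_n/4)$.

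On the event $\mathcal A=\{\max|\s-g|\le m_n/4\}$ we have $\s\ge m_n/4$ in $D_{2n}$ and $\s\le m_n$ in $D_{n+1}$. Hence the conditional probability that $\max_{D_{n+1}}\s>m_n$ is at most $1-\mu(\mathcal A)$. By \eqref{eq:shift} the mean of this quantity is $\Prob_{4n+1}(\s^*>m_n/4)$. Corollary~\ref{cor:growth} and \eqref{eq:cond} bound it by $e^{-n^c}$, which proves \eqref{eq:step}.

By monotonicity in the volume we may take $\La=D_{2^kL}$ with $k>j$. On its boundary $\s=\sg$, which is controlled by \eqref{eq:wall}. Since $\partial D_n\subset D_{n+1}$, summing \eqref{eq:step} over $n=2^iL$, $j\le i<k$, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:wet}]
The function $\ell$ is positive and nonincreasing, and $z^+\le1$. For $z\in(0,2)$ set $\lambda_L=L^{z-2}$, so that $\lambda_LL^2=L^z=\lambda_L^{-z/(2-z)}$.

If $z>z^+$, then \eqref{eq:cond} holds with some $\eps>0$ for $\lambda=\lambda_L$ and all large $L$, so $\ell(\lambda_L)\le CL^z$. If $z>z^-$, the same is true for infinitely many $L$. If $0<z<z^-$, then Proposition~\ref{pro:lower} gives $\ell(\lambda_L)\ge L^z$ for all large $L$. If $0<z<z^+$, it does so for infinitely many $L$. Since $\lambda_{L+1}/\lambda_L\to1$, these four statements prove the theorem.
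\end{proof}

\section{Probability of confinement: quenched estimates}\label{sec:steric}

In this section we prove Theorem~\ref{th:steric}. We use the results of Section~\ref{sec:wet} with $u=0$. Write $\La=\La_N$ and $\Omega_h=\{|\psi_x|\le h\text{ for every }x\in\La\}$.

\subsection{Probability upper bound}
Let $S=\sum_{x\in\La}(\psi_x+h)$. Let $\mu$ be the probability measure proportional to $e^{-\lambda S}\one_{\{\psi\ge-h\}}P^\sg_\La$. On $\Omega_h$ we have $S\le2hN^d$, so
\[
P_\La^\sg(\Omega_h)\le e^{2\lambda hN^d}E_\La^\sg\big[e^{-\lambda S};\,\psi\ge-h\big]\le\frac{e^{2\lambda hN^d}}{E_\mu[e^{\lambda S}]}\le e^{2\lambda hN^d-\lambda E_\mu[S]}.
\]
The measure $\mu$ is the model with wall $\sg-h$ and a boundary condition above that wall. Hence $\bE E_\mu[S]\ge\sum_{x\in\La}\E_\La^+[\psi_x]=(\ell(\lambda)+o(1))N^d$, and
\[
\liminf_{N\to\infty}F_N(h)\ge\lambda\big(\ell(\lambda)-2h\big).
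\]
Take $0<z<z^-$ and choose $\lambda$ with $\lambda^{-z/(2-z)}=3h$. For large $h$, Theorem~\ref{th:wet} gives $\ell(\lambda)\ge3h$. So the right--hand side is at least $\lambda h=ch^{-\tau(z)}$.

\subsection{Probability lower bound}
Take $z\in(z^+,1)$, $L=\lfloor h^{1/z}\rfloor$ and $\lambda=L^{z-2}$, so that $\lambda L^2\le h$. For $t\ge0$ let $\mu_t$ be proportional to $e^{-t\sum_x|\psi_x|}P_\La^\sg$. Then
\begin{equation}\label{eq:split}
-\log P_\La^\sg(\Omega_h)\le\int_0^\lambda\sum_{x\in\La}E_{\mu_t}|\psi_x|\,\dd t-\log\mu_\lambda(\Omega_h).
\end{equation}
Conditioning $\mu_t$ on $\psi\ge0$ gives $P_\La^+$ with pressure $t$. Conditioning it on $\psi\le0$ gives a measure $P_\La^-$, which is the mirror image of the model with medium $V(-\,\cdot)$ and wall $-\sg$. That model also satisfies H.1--H.4, with the same exponents. By FKG, $\mu_t$ lies stochastically between $P_\La^-$ and $P_\La^+$. Theorem~\ref{th:wet} therefore bounds the mean of the first term in \eqref{eq:split}, for large $h$, by
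\[
2N^d\int_0^\lambda t^{-z/(2-z)}\,\dd t\le CN^dh^{-\tau(z)}.
\]

For the second term we apply FKG to $\mu_\lambda$ and to $\mu_\lambda(\,\cdot\,|\,\psi\le h)$, which dominates $P_\La^-$. This gives
\[
\mu_\lambda(\Omega_h)\ge\prod_{x\in\La}P_\La^+(\psi_x\le h)\,P_\La^-(\psi_x\ge-h).
\]
The two factors are treated alike, so consider $\pi=P_\La^+(\psi_x\le h)$. By Proposition~\ref{pro:upper}, $\bE[1-\pi]\le e^{-L^c}$. Given the other heights, $\psi_x$ has density on $[0,\infty)$ proportional to
\[
\exp\big(-s^2/2+(m-\lambda)s-(T_\sg V)_x(s)\big),\qquad m=\frac1{2d}\sum_{y\sim x}(\s_y-\sg_x).
\]
This gives $[0,1]$ a mass of at least $\exp(-C(1+|m|+\tilde\xi_x)^2)$, where $\tilde\xi_x$ is the variable of H.3 for $T_\sg V$. Jensen's inequality and the fourth moment bound of Proposition~\ref{pro:upper} yield $\|\log\pi\|_2\le Ch^2$. Separating the cases $\pi\ge1/2$ and $\pi<1/2$,
\[
\bE[-\log\pi]\le2e^{-L^c}+Ch^2e^{-L^c/2}.
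\]
Hence $F_N(h)\le Ch^{-\tau(z)}$ for large $h$, uniformly in $N$. Letting $z\searrow z^+$ here, and $z\nearrow z^-$ in the previous subsection, proves Theorem~\ref{th:steric}. \qed

\section{Random--bond and random--field regimes}\label{sec:regimes}

\subsection{The scaling relation}
We prove Theorem~\ref{th:scaling}. Write $\eta^g_x=\eta_x(g_x+\cdot)$. The quantity $S_g$ of \eqref{eq:shiftZ} is then $X_L(\eta^g)-X_L(\eta)$, a difference of two variables with the same law. Optimizing over $t$ in \eqref{eq:avg} gives
\[
\uW(N)^2\le1+C\max_{R\le N}R^{2-d}\big(1+\var(X_R)^{1/2}\big).
\]
Since $d-2\le(d-1)/2$, Theorem~\ref{th:max} turns this into $2\zeta^++d-2\le\chi^+\vee\frac{d-1}2$.

For the converse, note that $\zeta^+\le1/2$ by Corollary~\ref{cor:apriori} and H.5. Fix $\theta\in(\zeta^+,1)$ and $\eps>0$. By Theorem~\ref{th:max} there is $\kappa_0>0$ such that $\E_r[(\s^*)^p]^{1/p}\le r^\theta$ for large $r$ and $p\le r^{\kappa_0}$. For $r<p^{1/\kappa_0}$ we use \eqref{eq:crude}. So Lemma~\ref{lem:osc} applies with $N=L$, $p=L^\kappa$ and $\Gamma=p^{C_0(1+1/\kappa_0)}$. For small $\kappa$ it gives
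\begin{equation}\label{eq:holder2}
\|\omega(r)\|_p\le L^\eps r^\theta\qquad\text{under }\Prob_L .
\end{equation}

Partition $\La_L$ into the maximal dyadic cubes $Q$ whose side $r$ satisfies $r\le\dist(Q,\La_L^c)$. Such a cube is within distance $3r$ of $\La_L^c$, so there are at most $C(L/r)^{d-1}$ of side $r$. Fix one of them. Within distance $r$ of $Q$ we have $|\s|\le\omega(5r)$.

Set $m=L^{2\eps}r^\theta$. Choose $g$ with $0\le g\le3m$, equal to $3m$ on $Q$, vanishing at distance $r$ or more from $Q$, and with $|\Delta g|\le Cm/r^2$. By \eqref{eq:shiftZ} with $f=-\Delta g$ and Jensen's inequality,
\[
X_L(\eta^g)-X_L(\eta)\ge-Cmr^{d-2}\big(m+E^0_{\La_L}[\omega(5r)]\big).
\]
The same bound applies with $(\eta^g,-g)$ in place of $(\eta,g)$. By \eqref{eq:holder2},
\begin{equation}\label{eq:shiftbound}
\|X_L(\eta^g)-X_L(\eta)\|_2\le Cm^2r^{d-2}.
\end{equation}

Let $Y$ be defined like $X_L$, with the integral restricted to $\{|\s|\le m\text{ on }Q\}$. By \eqref{eq:holder2}, $0\le X_L-Y\le\log2$ outside an event of probability at most $2(CL^{-\eps})^p$. The estimates behind \eqref{eq:crude} give $\|X_L-Y\|_4\le L^C$. Hence $\|X_L-Y\|_2\le C$.

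For $x\in Q$, the variable $Y(\eta)$ uses $\eta_x$ only on $[-m,m]$, while $Y(\eta^g)$ uses it only on $[2m,4m]$. By H.5 the two variables are therefore independent given the medium outside $Q$, once $L$ is large. Writing $\var_Q$ for the variance under this conditioning,
\[
\bE\var_Q(Y(\eta))\le\bE\var_Q\big(Y(\eta)-Y(\eta^g)\big)\le\|Y(\eta)-Y(\eta^g)\|_2^2 .
\]
With \eqref{eq:shiftbound} this gives $\bE\var_Q(X_L)\le Cm^4r^{2d-4}$. The Efron--Stein inequality over the partition yields
\[
\var(X_L)\le CL^{8\eps}\sum_{r\le L\text{ dyadic}}(L/r)^{d-1}r^{4\theta+2d-4}\le CL^{9\eps}\big(L^{d-1}+L^{4\theta+2d-4}\big).
\]
Let $\eps\searrow0$ and $\theta\searrow\zeta^+$. \qed

\subsection{Gaussian media}
We prove Theorem~\ref{th:values}. Hypothesis H.3 holds for every $\gamma>H$ in case (1), and for every $\gamma>0$ in case (2). So the upper bounds follow from Corollary~\ref{cor:apriori}.

For the lower bounds set $H=-1/2$ in case (2). Let $m=L^\eps W(L)$, so that $\Prob_L(\s^*>m)\to0$ by Theorem~\ref{th:max}. Choose the constant $f>0$ with $\max G_{\La_L}f=3m$. Then $f\le Cm/L^2$. Let $P'$ be the Gibbs measure with potentials $V_x(t)-ft$ and zero boundary condition. By \eqref{eq:shift}, $P'(2m\le\s^*\le4m)\to1$ in probability.

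Fix $\rho\in C_c^\infty(\R)$ with $\rho(t)=t$ on $[-5,5]$, and set $k(t)=-fm\rho(t/m)$. In case (1) add $k$ to each $V_x$, $x\in\La_L$. In case (2) add a suitable fixed multiple of $k$ to each white noise. For large $L$, this changes $V_x(t)$ by $-ft$ on $[-4m,4m]$ in both cases. Call $P''$ the resulting Gibbs measure. By scaling, the squared Cameron--Martin norm of the whole perturbation is at most
\[
CL^df^2m^{2-2H}\le CL^{d-4}m^{4-2H}.
\]

Suppose that this stays bounded along a sequence $L\to\infty$. The density of the perturbed medium with respect to $\bP$ is then bounded in $L^2$, so $P''(\s^*\le m)\to1$ in probability. But $P'$ and $P''$ have the same conditional law given $\{\s^*\le4m\}$. This is a contradiction. Hence $m^{4-2H}\ge L^{4-d}$ for all large $L$, and $\zeta^-\ge(4-d)/(4-2H)$.

In case (2) we now have $2\zeta^++d-2>(d-1)/2$. The last assertion therefore follows from Theorem~\ref{th:scaling}. \qed

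\end{document}
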